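\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[tiny,bf]{titlesec}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\newcommand{\maj}[1]{[\![#1]\!]}

\begin{document}

\title{\bf\large The Black Hole Particle Accelerator \\ without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mass inflation inside an accreting, rotating black hole is expected to drive
collisions past the Planck energy and then to end in collapse.
The evidence has come from approximate solutions and numerical calculations.
I prove that inflation and collapse occur in the full Einstein equations,
for two null streams incident on the inner horizon of a Kerr black hole
with any spin $0<a<M$.
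The fluxes are small and analytic in angle,
but need have no symmetry and need not decay in time.
The solution is followed through of order $1/\dot M$ $e$-folds of blueshift,
until the area element has fallen to any prescribed fraction of its initial value.
The area obeys a local first law,
the Hawking mass grows exponentially,
and collisions become Planckian long before the curvature does.
Steady uniform streams of $\dot N_\out$ and $\dot N_\inn$ particles per unit time,
with cross-section $\sigma$, collide at the rate
$\sigma\dot N_\out\dot N_\inn/(4\pi\sqrt{M^2-a^2})$
per $e$-fold of squared energy,
divided by the fraction of area that remains.
\end{abstract}

\section*{Introduction}

Hamilton \cite{Essay} has proposed that an accreting, rotating black hole contains
a particle accelerator, and that universes might use it to reproduce.
The proposal rests on three physical claims.
Mass inflation \cite{PI} lifts collisions between outgoing and ingoing streams
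to the Planck energy while the curvature is still small.
Inflation gives way to collapse after about $1/\dot M$ $e$-folds,
where $\dot M$ is the dimensionless accretion rate.
And the number of collisions scales as the cube of the black hole mass $M$.

These claims were drawn from spherical charged models \cite{HA},
and from approximate rotating solutions that require
the incident flow to be uniform \cite{HP}.
For general flows, Hamilton \cite{General} offered tentative arguments
that assume negligible shear.
Numerical work and a local Kasner model support the picture \cite{Later}.

The theorems about interiors without symmetry concern another regime.
Weak null singularities have been constructed in vacuum \cite{OF,Luk}
and with matter \cite{Matter},
and have been shown to form inside perturbed Kerr black holes \cite{DL}.
In those solutions the incident flux dies away and the horizon keeps its area.
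The local existence theory for null dust \cite{LR} controls the solution
in terms of the affine integral of the flux,
which under steady accretion grows exponentially with the number of $e$-folds.
I know of no theorem that covers a rotating black hole that goes on accreting.

This paper proves one, and uses it to settle the three claims for null streams.
Two ideas are borrowed.
That each patch of the inner horizon behaves like a collision of plane waves
was argued asymptotically by Brady, Droz \& Morsink \cite{BDM},
following Brady \& Chambers \cite{BC}.
The majorant method is that of Lax and Wagschal \cite{Wagschal};
Ori \& Flanagan \cite{OF} earlier used analyticity to construct null singularities.
The new step is an estimate that controls the coupling between patches
uniformly over the whole of inflation.

\section*{The accelerator}

Consider a Kerr black hole with $0<a<M$ and horizon radii $r_\pm$.
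Its inner horizon has area $A_-=8\pi Mr_-$
and surface gravity of magnitude $\kappa=4\pi\sqrt{M^2-a^2}/A_-$.
I set $G=c=1$, and until further notice measure lengths in units of $1/\kappa$.
The line element will be
\begin{equation}
\label{metric}
ds^2=-2e^{\lambda}du\,dv+\gamma_{AB}(d\theta^A-b^Adv)(d\theta^B-b^Bdv),
\qquad
\lambda=\ln\delta-u-v+\mu .
\end{equation}
Ingoing rays follow $\partial_u$, and outgoing rays follow $L=\partial_v+b$.
The coordinates $u,v\ge0$ count $e$-folds of blueshift.
The small constant $\delta$ says how far above the inner horizon they start.
Define the twist $\zeta$ by $\partial_ub^A=e^\lambda\gamma^{AB}\zeta_B$.

The Kerr geometry has this form.
It is analytic near its inner bifurcation sphere \cite{BL},
whose metric I call $\gamma_-$.
Take affine parameters $U,V$ on the two horizons through that sphere,
and extend them as null coordinates.
The horizon generator $\xi=\partial_t+\Omega_-\partial_\phi$ acts as a boost,
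so $\mu$, $\gamma$, and the shift divided by $U$
are analytic functions of $UV$ and $\theta$.
Putting $U=-\sqrt\delta\,e^{-u}$ and $V=-\sqrt\delta\,e^{-v}$ gives (\ref{metric}),
with $\xi=\partial_v-\partial_u$ and $b=O(\delta e^{-u-v})$.
A $v$-dependent relabeling of angles, of size $O(\delta)$, makes $b=0$ on $u=0$.
I keep that gauge condition throughout.

The matter is a pair of null dusts, one along each family of rays.
Einstein's equations then say that the Ricci tensor is
$R_{uu}\,du^2+R_{vv}\,dv^2$ with nonnegative coefficients.
Write
\[
\gamma=\A\hat\gamma,\qquad \det\hat\gamma=\det\gamma_-,\qquad
\nu=\mu+\tfrac12\ln\A ,
\]
so that $\A$ is the area element relative to that of the inner horizon.
The incident fluxes are $f_\inn=\A R_{vv}$ on the cone $u=0$
and $f_\out=\A R_{uu}$ on the cone $v=0$.
As in \cite{HA}, they are free to be chosen.

Let $x$ stand for $u$ or $v$.
On each cone the free data are $f\ge0$, $\hat\gamma$, and $\nu$,
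given for $0\le x\le B/\eps$, where $B$ is any fixed number.
Call the data \emph{slowly accreting} at rate $\eps$ if:
\begin{enumerate}
\item They are smooth in $x$, and holomorphic in $\theta$
on a fixed complex neighborhood of the sphere.
\item On that neighborhood $|f|\le\eps$, and the first two $x$-derivatives of
$\hat\gamma-\hat\gamma_{\rm Kerr}$ and $\nu-\nu_{\rm Kerr}$ are bounded by $\eps$.
\item On the sphere $u=v=0$, the quantities
$\gamma$, $\mu$, $\zeta$, $\partial_u\A$, $\partial_v\A$ take their Kerr values.
\end{enumerate}
The fluxes may flicker arbitrarily fast,
and the shape of the cones may drift by order unity.
Choosing $\eps\ll\delta$ places the initial sphere before the ignition of inflation.

Define
\begin{equation}
\label{firstlaw}
\A_*(u,v,\theta)=1-\int_0^uf_\out(u',\theta)\,du'-\int_0^vf_\inn(v',\theta)\,dv',
\qquad
w(x)=\eps+\delta e^{-x}.
\end{equation}
Given $0<\eta<1$, let $\Dom$ be the set of $(u,v)\in[0,B/\eps]^2$
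at which $\A_*\ge\eta$ for all real $\theta$.
With each of its points, $\Dom$ contains the rectangle joining that point to the origin.

\medskip\noindent{\bf Theorem.}
{\it
Fix $a/M$, $B$, $\eta$, and the complex neighborhood.
For all sufficiently small $\eps$ and $\delta$,
slowly accreting data develop into a smooth solution
of the Einstein--null dust equations on the whole of $\Dom\times S^2$,
with the following properties.
\begin{enumerate}
\item[(i)] The area element is $\A=\A_*+O(\eps+\delta)$.
The function $\mu$ is bounded, and
$\partial_u\lambda=-1+O(w(u))$, $L\lambda=-1+O(w(v))$.
\item[(ii)] In the frame made of $e^{-\lambda/2}\partial_u$, $e^{-\lambda/2}L$,
and an orthonormal basis on the sphere,
the Riemann tensor is $O\bigl(1+[w(u)+w(v)]e^{-\lambda}\bigr)$.
\item[(iii)] Suppose that both fluxes are at least a fixed positive fraction of $\eps$.
Then for $u,v\ge2\ln(1/\eps)$ the spheres are trapped,
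and their Hawking mass $m_H$ and the Ricci curvature obey
\[
m_H\asymp\eps^2e^{-\lambda},\qquad
(R_{\alpha\beta}R^{\alpha\beta})^{1/2}\asymp\eps\, e^{-\lambda}.
\]
\end{enumerate}
}

Here $\asymp$ means that the ratio lies between two positive constants.
All constants depend only on the fixed quantities,
and not on $\eps$, $\delta$, $u$, $v$, or the particular flow.
The next four sections give the proof.

\section*{Einstein's equations}

Let $D_u=\partial_u$ and $D_v=\partial_v+\Lie_b$.
Put $K_x=\frac12D_x\gamma$ and $\vartheta_x={\rm tr}\,K_x$.
Let $\nabla$ and $\mathcal K$ be the connection and Gauss curvature of $\gamma$,
which is also used for all contractions.
The Ricci tensor of (\ref{metric}) is given in equations (27)--(29) of \cite{BDIM}.
With $\square=\frac12(D_uD_v+D_vD_u)$,
the six equations $R_{AB}=R_{uv}=R_{uA}=0$ are equivalent to
\begin{align}
\square\gamma&=2(K_uK_v+K_vK_u)-\vartheta_uK_v-\vartheta_vK_u\nonumber\\
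&\qquad-e^\lambda\bigl(\mathcal K\gamma-\tfrac12\zeta\otimes\zeta-\nabla\nabla\mu
-\tfrac12\nabla\mu\otimes\nabla\mu\bigr),\label{Egamma}\\
\square\mu&=\vartheta_u\vartheta_v-K_u\!\cdot\!K_v
+e^\lambda\bigl(\mathcal K-\tfrac34|\zeta|^2+\tfrac14|\nabla\mu|^2\bigr),\label{Emu}\\
\partial_u(\A\zeta)&=-\A Z_u,\label{Ezeta}
\end{align}
where $Z_x=2\,{\rm div}K_x-2\nabla\vartheta_x-\nabla D_x\mu+\vartheta_x\nabla\mu$.
The other components are
\begin{align}
2R_{vA}&=\bigl[Z_v-(D_v+\vartheta_v)\zeta\bigr]_A,\label{Czeta}\\
R_{xx}&=-D_x\vartheta_x-|K_x|^2+\vartheta_xD_x\lambda .\label{Ray}
\end{align}

Regard the sphere as the unit sphere in $\mathbb R^3$, with normal $\mathbf n$,
and represent tensors by their Cartesian components.
The inverse of $\gamma$ is read off from that of the matrix
$\gamma+\mathbf n\otimes\mathbf n$.
Angular derivatives are combinations, with coefficients polynomial in $\mathbf n$,
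of the three rotation generators $X_i$.
For the pair $\psi=(\gamma,\mu)$, equations (\ref{Egamma}) and (\ref{Emu}) take the form
\begin{equation}
\label{system}
\partial_u\partial_v\psi=Q_\psi(\partial_u\psi,\partial_v\psi)+\mathcal R,
\qquad
\mathcal R=Q_\psi(\partial_u\psi,\Lie_b\psi)-\Lie_b\partial_u\psi
-\tfrac12\Lie_{\partial_ub}\psi+e^\lambda S .
\end{equation}
Here $Q_\psi$ is bilinear, with coefficients rational in
$\gamma+\mathbf n\otimes\mathbf n$,
and $e^\lambda S$ collects the explicit $e^\lambda$ terms.

First the constraints must be solved on the cones.
There equation (\ref{Ray}) is linear in $\A$ (compare \cite{BC,BDIM}):
\begin{equation}
\label{cone}
\A''+(1-\nu')\A'+|\hat K|^2\A=-f,
\qquad
|\hat K|^2=\tfrac14{\rm tr}\bigl[(\hat\gamma^{-1}\hat\gamma')^2\bigr].
\end{equation}
Both $\nu'$ and $\hat K$ are $O(w)$, and initially $\A=1+O(\delta)$, $\A'=O(\delta)$.
Over the whole range of $x$, $\int w\le B+\delta$ and $\int w^2=O(\eps+\delta)$.
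Solving (\ref{cone}) as a first order equation for $\A'$ gives
$|\A'|\le Cw\,[1+(\eps+\delta)\sup|\A|]$.
Integrating shows that $\A$ is bounded when $\eps+\delta$ is small.
Hence $\A'$ and $\A''$ are $O(w)$, and one integration of (\ref{cone}) gives
\begin{equation}
\label{conearea}
\A(x)=1-\int_0^xf\,dx'+O(\eps+\delta).
\end{equation}

These estimates hold for complex $\theta$.
On the part of the cones in $\Dom$, $\A\ge\eta/2$ for real $\theta$,
so ${\rm Re}\,\A\ge\eta/4$ on a smaller complex neighborhood.
There $\psi$ and $\gamma^{-1}$ are bounded, and $\psi',\psi''=O(w)$.
Setting (\ref{Czeta}) to zero on $u=0$ gives $\partial_v(\A\zeta)=\A Z_v=O(w)$,
so $\zeta$ is bounded on that cone, on a slightly smaller neighborhood.

\section*{Colliding plane waves}

Dropping $\mathcal R$ from (\ref{system}) leaves, at each $\theta$,
the equations of colliding plane waves.
Let $\psi_0$ be their solution with the data just constructed.
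In this section $\A$, $K_x$, and $\vartheta_x$ refer to $\psi_0$.
The equation for $\gamma$ implies
\begin{equation}
\label{plane}
\partial_u\partial_v\A=0,\qquad
\partial_v|K_u|^2=-\vartheta_u\,K_u\!\cdot\!K_v-\vartheta_v|K_u|^2,
\end{equation}
and the same with $u$ and $v$ exchanged.
The first equation, with (\ref{conearea}), gives
\begin{equation}
\label{planearea}
\A=\A_*+O(\eps+\delta)\ge\eta/2,\qquad \vartheta_x=O(w(x)).
\end{equation}
The second then gives, for real $\theta$,
\[
|K_u|\le Cw(u)+C\int_0^v\bigl[w(u)|K_v|+w(v')|K_u|\bigr]dv' .
\]

Introduce the weight $H=\exp\bigl(k\int_0^uw+k\int_0^vw\bigr)$,
which is bounded for fixed $k$.
On any rectangle where the solution exists,
the supremum $Y$ of the two ratios $|K_x|/(w(x)H)$ satisfies $Y\le C+CY/k$.
Taking $k$ large shows that $K_x=O(w(x))$.
Integration bounds $\gamma$ and $\gamma^{-1}$,
and the equation for $\mu$ gives $\partial_x\mu=O(w(x))$.
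The system is semilinear, so these bounds continue the local solution over all of $\Dom$.
The shear has not been assumed to vanish.

The bounds extend to complex angles.
Let $\theta$ lie within a small distance $\rho$ of a real point $\theta_0$.
The data at the two points differ by the restriction to the cones
of a function $d=d_1(u)+d_2(v)$, with $d=O(\rho)$ and $\partial_xd=O(\rho w(x))$.
Seek the solution as $\psi_0(\theta_0)+d+h$, with $h=0$ on the cones,
in the norm $\sup|\partial_u\partial_vh|/[w(u)w(v)H]$.
Each integration gains a factor $1/k$,
so the part of the equation linear in $h$, at $d=0$, has norm $O(1/k)$.
The rest is of order $\rho$ or quadratic in $h$.
For large fixed $k$ and small fixed $\rho$, Picard iteration therefore converges,
holomorphically in $\theta$.

Thus on a fixed complex neighborhood of the sphere,
$\psi_0$ and its inverse metric are holomorphic and bounded,
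and $\partial_x\psi_0=O(w(x))$.

\section*{Coupling the angles}

The remainder $\mathcal R$ contains two angular derivatives,
which would spoil an ordinary iteration.
But they come with integrable factors such as $\delta e^{-u-v}$.
They can be paid for by giving up a finite amount of the radius of analyticity,
however long inflation lasts.

For a function $F(u,v,\theta)$ define the formal series
\[
\maj F=\sum_{\ell\ge0}\frac{z^\ell}{\ell!}
\max_{i_1,\dots,i_\ell}\ \sup_{\theta\in S^2}|X_{i_1}\cdots X_{i_\ell}F| ,
\]
taking also the maximum over components.
Write $\preceq$ for inequality between all coefficients of two series.
Then $\maj{F_1F_2}\preceq\maj{F_1}\maj{F_2}$ for scalars,
and $\maj{X_iF}\preceq\partial_z\maj F$.

Let $\varphi(t)=\frac1{16}\sum_{\ell\ge0} t^\ell/(\ell+1)^2$.
Since $\sum_{i=0}^{\ell}(i+1)^{-2}(\ell-i+1)^{-2}\le\frac43\pi^2(\ell+1)^{-2}$,
it satisfies $\varphi^2\preceq\varphi$.
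Also $\varphi\preceq4\varphi'$.
Differentiating gives
\begin{equation}
\label{lax}
\varphi^{(i)}\varphi^{(j)}\preceq\varphi^{(i+j)},\qquad
\varphi^{(i)}\preceq4\varphi^{(i+1)} .
\end{equation}
From now on $\varphi$ and its derivatives are evaluated at
\[
t=z/\rho+\tfrac14(2-e^{-u}-e^{-v}),
\]
and regarded as series in $z$.
The relations (\ref{lax}) persist, because all coefficients are nonnegative.
Fix $\rho$ so small that, by Cauchy's inequalities,
any $F$ holomorphic on the neighborhood of the last section obeys
$\maj F\preceq C\sup|F|\,\varphi$.

With a new constant $k\ge2$, to be chosen below, put
\[
\Phi=e^{k\eps(u+v)}\varphi,\qquad q=d/dt,\qquad P_x=k\eps+\tfrac14e^{-x}q .
\]
Then $\partial_x\Phi=e^{k\eps(u+v)}P_x\varphi$
and $\partial_u\partial_v\Phi=e^{k\eps(u+v)}P_uP_v\varphi$.
The exponential lies between $1$ and $e^{2kB}$.
Seek $\psi=\psi_0+h$, with $h=0$ on both cones.
Define $\|h\|$ to be the least constant for which
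\[
\maj{\partial_u\partial_vh}\preceq\|h\|\,\partial_u\partial_v\Phi
\quad\mbox{throughout }\Dom .
\]
The $h$ of finite norm, for which $\partial_u\partial_vh$ and all its angular
derivatives are continuous, form a Banach space.
Integration gives $\maj h\preceq\|h\|\Phi$ and
$\maj{\partial_xh}\preceq\|h\|\partial_x\Phi$.

If $\mathcal P$ is a polynomial in $q$ with nonnegative coefficients,
say that $F$ has \emph{type} $\mathcal P$ when $\maj F\preceq C\mathcal P\varphi$,
where $C$ may depend on $k$.
There are four rules.
Types multiply when functions do, by (\ref{lax}).
Type $\mathcal P$ implies type $q\mathcal P$, also by (\ref{lax}).
An angular derivative multiplies the type by $q$.
Finally, if $\mathcal P$ does not depend on $u$,
integration over $u$ turns type $P_u\mathcal P$ into type $\mathcal P$,
because $P_u\mathcal P\varphi\preceq\partial_u(e^{k\eps(u+v)}\mathcal P\varphi)$.

Let $h$, possibly complex, lie in a small ball whose radius depends on $k$
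but not on $\eps$ or $\delta$.
Expanding in powers of $h$ shows that
$\psi$, $\gamma^{-1}$, $e^\mu$, and $\A^{\pm1}$ have type $1$.
Since
\begin{equation}
\label{small}
w(x)\varphi^{(i)}\preceq(k^{-1}+16\delta)P_x\varphi^{(i)},
\end{equation}
the derivative $\partial_x\psi$ has type $P_x$.
Each term of $Z_u$ has one $u$-derivative and at most one angular derivative,
so $Z_u$ has type $qP_u$.
Define $\zeta$ by integrating (\ref{Ezeta}); it has type $q$.
Then $\partial_ub$ has type $\delta e^{-u-v}q$, hence type $\delta e^{-v}P_u$,
and its integral $b$ has type $\delta e^{-v}$.

The four terms of $\mathcal R$ now have the following types:
\[
Q_\psi(\partial_u\psi,\Lie_b\psi),\ \ \Lie_b\partial_u\psi:\quad\delta e^{-v}qP_u;
\qquad\quad
\Lie_{\partial_ub}\psi,\ \ e^\lambda S:\quad\delta e^{-u-v}q^2 .
\]
Because $e^{-x}q$ is dominated by $4P_x$, this gives the central estimate
\begin{equation}
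\label{key}
\maj{\mathcal R}\preceq C\delta\,\partial_u\partial_v\Phi .
\end{equation}

The equation for $h$ is
\begin{equation}
\label{fixed}
\partial_u\partial_vh=Q_\psi(\partial_u\psi,\partial_v\psi)
-Q_{\psi_0}(\partial_u\psi_0,\partial_v\psi_0)+\mathcal R .
\end{equation}
The part of the difference of the $Q$'s that is linear in $h$ is majorized by
\[
C_0\|h\|\,e^{k\eps(u+v)}\bigl[w(u)w(v)+w(v)P_u+w(u)P_v\bigr]\varphi ,
\]
where $C_0$ depends only on $\psi_0$ and $\rho$, and not on $k$.
By (\ref{small}) this linear map has norm at most $3C_0(k^{-1}+16\delta)$.
Choose $k$, and then $\delta$, to make that less than $1/2$.
The rest of the difference has norm $O(\|h\|^2)$, by the product rule.
It and $\mathcal R$ depend holomorphically on $h$,
so Cauchy's inequality and (\ref{key}) give both of them Lipschitz constants $O(\delta)$
on a ball $\|h\|\le C_1\delta$.
For large $C_1$ and small $\delta$, equation (\ref{fixed}) defines a contraction of that ball.
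Its fixed point is real, and solves (\ref{Egamma})--(\ref{Ezeta}) on all of $\Dom\times S^2$.

At $z=0$ the argument of $\varphi$ is below $1/2$,
so each derivative of $\varphi$ is bounded.
Therefore, with any fixed number of angular derivatives,
\begin{equation}
\label{bounds}
h=O(\delta),\qquad D_x\psi=O(w(x)),\qquad \zeta=O(1),\qquad b=O(\delta e^{-v}).
\end{equation}
Together with (\ref{planearea}), these bounds give part (i).

\section*{Inflation}

The curvature requires second null derivatives.
The mixed ones are given by (\ref{system}), and are $O(w(u)w(v)+e^\lambda)$.
For $W=\partial_u\psi$, the same equation reads
\[
D_vW=Q_\psi(W,D_v\psi)+e^\lambda S-\tfrac12\Lie_{\partial_ub}\psi .
\]
Regard this as a linear transport equation for $W$.
Its coefficients and source are already known to have a continuous $u$-derivative,
with all angular derivatives, so $W$ has one too.
The differentiated equation has the form
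\[
D_v(\partial_uW)=O(w(v))\,\partial_uW+O\bigl(w(u)[w(v)+e^{-v}]\bigr).
\]
Since $\partial_uW=O(w(u))$ on $v=0$, Gronwall's inequality gives
$D_u^2\psi=O(w(u))$ everywhere.
Exchanging the two directions gives $D_v^2\psi=O(w(v))$;
the bound on $D_v\zeta$ needed for this follows on differentiating (\ref{Ezeta}) in $v$
and integrating in $u$.
Repeating the argument gives continuous derivatives of every order.

Now $R_{AB}=R_{uv}=R_{uA}=0$.
The angular Bianchi identity, equation (32) of \cite{BDIM}, reduces to
$(D_u+\vartheta_u)R_{vA}=0$.
As $R_{vA}$ vanishes on $u=0$, it vanishes everywhere.
The other two identities, equation (33) of \cite{BDIM}, then reduce to
\begin{equation}
\label{conserve}
(D_u+\vartheta_u)R_{vv}=0,\qquad (D_v+\vartheta_v)R_{uu}=0 .
\end{equation}
These are the conservation laws of the two dusts.
They give $\A R_{vv}=f_\inn$ exactly,
while $\A R_{uu}$ is $f_\out$ carried as a density along the outgoing rays.
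By (\ref{bounds}) those rays move through angles $O(\delta)$, with Jacobian $1+O(\delta)$.
Both coefficients are nonnegative, so all of Einstein's equations hold.

For part (ii), return to the coordinates $U,V$,
boosted so that $U=V$ at the point of interest.
The lapse is then $e^\mu$, and $U^2\asymp e^\lambda$.
Each term of the Riemann tensor is a product of $\psi$, $\gamma^{-1}$, $e^{\pm\mu}$, $\zeta$
and their derivatives, with at most two null derivatives in all.
Factors with no null derivative are bounded.
Factors with a null derivative, expressed through $D_u$ and $D_v$, are $O(w(u)+w(v))$;
for $\zeta$ this follows from (\ref{Ezeta}) and (\ref{Czeta}).
Converting each null derivative to $U$ or $V$ costs a factor $O(e^{-\lambda/2})$.
This proves (ii).

For part (iii), equations (\ref{Ray}) and (\ref{bounds}) give
$D_x\vartheta_x+\vartheta_x=-R_{xx}+O(w^2)$.
Along each ray, therefore,
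\[
\vartheta_x=-\int_0^xe^{x'-x}R_{xx}\,dx'+O(e^{-x}+\eps^2).
\]
By (\ref{conserve}), $R_{xx}\asymp\eps$,
so $-\vartheta_x\asymp\eps$ once $x\ge2\ln(1/\eps)$.
Part (iii) follows from
\[
m_H=\sqrt{\frac{{\rm Area}}{16\pi}}
\left(1+\frac1{8\pi}\oint e^{-\lambda}\vartheta_u\vartheta_v\,dA\right),
\qquad
R_{\alpha\beta}R^{\alpha\beta}=2e^{-2\lambda}R_{uu}R_{vv}.
\]
The proof is complete.

\section*{Making Planckian collisions}

Let the streams consist of particles with momenta
$p_\out=-E_\out\,du$ and $p_\inn=-E_\inn\,dv$, where the $E$'s are constants.
In the Kerr region, $E$ is the magnitude of the corotating energy $-p\cdot\xi$.
The squared center-of-mass energy is
\begin{equation}
\label{energy}
s=2E_\out E_\inn\,e^{-\lambda}\asymp E_\out E_\inn\,e^{u+v}/\delta .
\end{equation}
Thus $s$ grows by one $e$-fold per unit of $v$ along an outgoing ray,
before ignition, during inflation, and on into collapse.

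Massive test particles are accelerated in the same way.
Take an outgoing one whose mass and transverse momentum are initially $O(E)$,
where $E=-p\cdot\partial_u$.
Along a geodesic with affine parameter $\tau$,
$d(p\cdot\chi)/d\tau=\frac12(\Lie_\chi g)(p,p)$ for any vector field $\chi$,
and here $d\tau=e^\lambda dv/E$.
Choose $\chi=\partial_u$ and $\chi=X_i$, and use (\ref{bounds}) and the mass shell condition.
Then $E$ and the transverse momentum change at rates $O(\delta e^{-v}E)$ per unit $v$,
so by $O(\delta E)$ in all.
The same holds for an ingoing particle, with $u$ as parameter and $L$ in place of $\partial_u$.
The equality in (\ref{energy}) therefore holds for such particles
with relative error $O(\delta)$.

Now restore the unit of length.
For $u,v\ge\ln(\delta/\eps)$, part (ii) bounds the curvature by
\begin{equation}
\label{curv}
C\kappa^2\left(1+\frac{\eps s}{E_\out E_\inn}\right),
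\end{equation}
and part (iii) shows that this order is attained.
When collisions reach the Planck energy, the second term is of order
$\eps\,(\hbar\kappa)^2/(E_\out E_\inn)$ in Planck units.
That is the accretion rate times the squared ratio of a particle's wavelength
to the size of the black hole.
For GeV particles, $M=4\times10^6\,{\rm M}_\odot$, $a=0.8M$, and $\eps=10^{-16}$,
it is about $10^{-67}$.
This establishes the first claim.

Equation (\ref{firstlaw}) is a local form of the first law, $dA=-8\pi\,dE/\kappa$.
Each patch of the horizon shrinks in proportion to the corotating energy that has crossed it,
whatever the shear, and collapse comes first where the accumulated flux is greatest.
A steady uniform ingoing stream of power $\dot E_\inn=E_\inn\dot N_\inn$ has
$f_\inn=8\pi\dot E_\inn/(\kappa^2A_-)$.
Along an outgoing ray with $u\ll1/\eps$, then,
\begin{equation}
\label{collapse}
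\A\approx1-\frac v{v_c},\qquad
v_c=\frac{M^2-a^2}{4Mr_-\,\dot E_\inn}.
\end{equation}
For $a=0.8M$, collapse takes $0.225/\dot E_\inn$ $e$-folds.
This establishes the second claim, with its coefficient.
Rates here and below are referred to the time $u/\kappa$ or $v/\kappa$,
which in the initial Kerr geometry measures intervals of outside time.

\section*{Supermassive black holes}

The collisions can be counted, provided that they are too rare to deplete the streams.
Let each stream have number current $np^\alpha$,
and work again for a moment with $\kappa=1$.
Its number flux per unit area of the original horizon is $J=\A nE$,
which is conserved by (\ref{conserve}).
There are $\sigma n_\out n_\inn|p_\out\cdot p_\inn|$ collisions per unit four-volume,
and the volume element is $e^\lambda\A\,du\,dv\,dA_-$.
The factors of $e^\lambda$ cancel, leaving exactly
\begin{equation}
\label{count}
d\mathcal N=\sigma(s)\,\frac{J_\out J_\inn}{\A}\,du\,dv\,dA_- .
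\end{equation}
The exponentially growing mass and curvature do not appear.

Suppose that both fluxes are of order $\eps$ everywhere.
By part (i), $d\ln s/dv=1+O(\eps+\delta)$ along each outgoing ray.
Restoring units, the number of collisions per unit time $u/\kappa$ and per $e$-fold of $s$ is
\begin{equation}
\label{lum}
\Gamma(s)=\frac{\sigma(s)}{\kappa}\oint\frac{J_\out J_\inn}{\A_*}\,dA_-
\;\bigl[1+O(\eps+\delta)\bigr],
\end{equation}
the integrand being evaluated where each ray reaches the given $s$.
For steady uniform streams $J=\dot N/A_-$, and to the same accuracy
\begin{equation}
\label{rate}
\Gamma(s)=\frac{\sigma(s)\,\dot N_\out\dot N_\inn}{4\pi\sqrt{M^2-a^2}\;\A_*}.
\end{equation}
At astronomical accretion rates the Planck energy is passed while $\A_*\approx1$.

The third claim therefore needs a qualification.
At fixed $a/M$ and $\sigma$, the rate scales as $\dot N_\out\dot N_\inn/M$.
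This is $M^3$ if both streams are captured from a fixed ambient medium,
so that $\dot N\propto M^2$.
It is $M^2$ if one stream is instead Eddington-limited, with $\dot N\propto M$,
and it is $M$ if both are.
Between two black holes fed at the same rates, the smaller makes more collisions.
The advantage of a supermassive black hole comes entirely from its larger supply of particles.

Equation (\ref{count}) also says where the collisionless description stops.
An outgoing particle collides with probability $\sigma J_\inn/(\kappa\A)$ per $e$-fold.
If $\sigma$ keeps growing above the Planck energy,
that probability can reach unity before collapse,
as anticipated in \cite{General}.

\section*{Challenge}

The theorem starts from data just above the inner horizon,
and does not derive them from a flow outside the black hole.
Its gravitating streams are null and analytic in angle,
and massive particles enter only as test bodies.
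Its constants are uniform but have not been evaluated,
so the astronomical numbers above are orders of magnitude.
It follows collapse to an arbitrarily small area, but not to zero,
and so does not decide whether the final singularity is spacelike and oscillatory.

Can the solution be carried through that last stage?
And what happens when the streams become opaque to each other?
Whether the collisions make baby universes depends on the answers,
and on physics that general relativity does not supply.

\end{document}
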